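\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\usepackage{cleveref}

\DeclarePairedDelimiter{\set}{\{}{\}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\E}{E}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hQ}{\hat{\mathbb Q}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{utheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
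\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Monochromatic sums and products of two infinite sets of rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{sums and products, partition regularity, ultrafilters, tensor product, affine group}
\subjclass[2020]{Primary: 05D10. Secondary: 54D80, 37A44}

\begin{document}
\begin{abstract}
We prove that for every finite colouring of $\Q$ there are infinite sets $B$ and $C$ such that all sums $b+c$ and all products $bc$, for $b\in B$ and $c\in C$, have the same colour. In terms of ultrafilters, a single colour class belongs to $u\oplus v$, $v\oplus u$, $u\odot v$ and $v\odot u$, for suitable nonprincipal $u$ and $v$. To reconcile the two orders we show that, on average, the first coordinate of a tensor pair affects the colours of the sum and of the product only through its image in a compact abelian group.
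\end{abstract}
\maketitle

In~\cite{hindman}, Hindman constructed a finite colouring of $\N$ for which no infinite set has all its pairwise sums and products in one colour class. Later proofs appear in~\cite{HIL,RW}, and~\cite{HIL} has a negative result of the same kind for sets of rationals whose denominators involve finitely many primes. Finite patterns behave in the opposite way. Moreira~\cite{moreira} found monochromatic $\set{x,x+y,xy}$ in $\N$, and Bowen and Sabok~\cite{BS} found $\set{x,y,x+y,xy}$ in $\Q$. All sums and products of $k$ elements were obtained by Alweiss~\cite{alweiss} in $\Q$, and in the recent preprint~\cite{openai} in $\N$.

Between these two groups of results lies the following question. Does every finite colouring admit \emph{two} infinite sets $B$, $C$ such that $(B+C)\cup BC$ is monochromatic? This is the sum-product counterpart of the $B+C$ theorem of Moreira, Richter and Robertson~\cite{MRR}, and over $\N$ it is one of the problems on infinite configurations surveyed in~\cite{KMRR}. The method of~\cite{moreira} applies when one of the two sets is finite, and~\cite{BHL} covers measurable colourings of the reals. For arbitrary colourings and two infinite sets, as far as we know, the question was open over $\N$, $\Q$ and $\mathbb R$ alike. We answer it positively over $\Q$, hence over every field of characteristic zero. We do not settle it over $\N$.

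\begin{utheorem}[\Cref{thm:main}]
For every finite colouring of the positive rationals there is a colour class $A$ with the following properties.
\begin{enumerate}
\item There are infinite sets $B$, $C$ of positive rationals such that $b+c\in A$ and $bc\in A$ for all $b\in B$ and $c\in C$.
\item There are nonprincipal ultrafilters $u,v$ such that $A$ belongs to each of $u\oplus v$, $v\oplus u$, $u\odot v$ and $v\odot u$.
\end{enumerate}
\end{utheorem}

Half of this is within reach of known results. The ergodic theorem of Bergelson and Moreira~\cite{BM} and Bergelson's intersectivity lemma~\cite{bergelson} give $u,v$ with $A\in u\oplus v$ and $A\in u\odot v$, that is, sequences with $b_i+c_j,\,b_ic_j\in A$ whenever $i<j$. The difficulty is to treat the pairs with $i>j$ at the same time.

Our plan has a parallel in the work of Di Nasso, Luperi Baglini, Mennuni, Pierobon and Ragosta on congruences in $\beta\Z$~\cite{SD}. They show that a relation defined through tensor pairs may fail to be symmetric, and they use the intersectivity lemma to put a set in $u\oplus v$ and its complement in $v\oplus u$. They also show that the defect disappears when the relation depends only on the image of the ultrafilters in the compact group $\hat\Z$, where the order of the summands is forgotten. Something similar happens for the relation ``$b+c\in A$ and $bc\in A$''. Since $\Q$ has no remainder classes, the analogue of $\hat \Z$ is a compact group which records multiplicative characters together with linear and quadratic phases. Our key step, \Cref{thm:first}, says that on average the first coordinate of a tensor pair matters only through its image in this group.

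Some other ingredients have precedents. These same three kinds of functions govern $\set{x,y,x+y,xy}$ in prime fields, by work of Green and Sanders~\cite{GS}. Averages over the affine group were introduced in this context in~\cite{BM}; see also~\cite{kousek}. We build $B$ and $C$ by a back-and-forth as in~\cite{MRR,host}, and Schur's theorem was used to produce a pattern with two infinite sets in~\cite{DJ}.

After fixing notation in \Cref{sec:prelim}, we attach in \Cref{sec:orders} a kernel to each $A\subseteq\Q$, and reduce the Main Theorem to showing that, for some colour class, the kernel overlaps its transpose. \Cref{sec:sum} isolates the functions of $b+c$ that contribute to the kernel, and \Cref{sec:first} contains the key step. In \Cref{sec:fourier} we compute the relevant Fourier coefficients, and in \Cref{sec:schur} we finish the proof inside the compact group. \Cref{sec:final} collects some remarks and open problems.

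\section{Preliminaries}\label{sec:prelim}

Let $\beta\Q$ be the space of ultrafilters on the discrete set $\Q$. We have $G\in u\otimes v$ iff $\set{b:\set{c:(b,c)\in G}\in v}\in u$, and $u\oplus v$, $u\odot v$ are the images of $u\otimes v$ under sum and product. A realisation $(b,c)$ of $u\otimes v$ is a \emph{tensor pair}; informally, $c$ is chosen after $b$. We identify subsets of $\Q$ with clopen subsets of $\beta\Q$, and bounded functions on $\Q$ with their continuous extensions.

The maps $x\mapsto rx+t$, for $r\in\Q^\times$ and $t\in \Q$, form a solvable group, so they preserve a regular Borel probability measure $\mu$ on $\beta\Q$. We fix one, and write $L^p$ for $L^p(\mu)$. Bounded subsets of $\Q$ are null, because they have infinitely many disjoint translates. For a bounded function $F$ on $\Q$ we set $\Av_bF(b)\coloneqq\int F\dd\mu$. This average is invariant under affine changes of variable and ignores finitely many values of $b$.\footnote{It is only finitely additive, so we may not exchange it with another average or with an integral. The iterated average $\Av_b\Av_c$ is the analogue of a tensor product of ultrafilters.} For a bounded family $(v_b)$ in a Hilbert space, the vector $\Av_bv_b$ is defined weakly, and lies in the closed convex hull of the family.

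We use the unitary operators $T_tf(x)\coloneqq f(x+t)$ and $M_rf(x)\coloneqq f(rx)$. Let $\cZ$ and $\cI$ be the $\sigma$-algebras of sets that are invariant, up to null sets, under all translations and under all dilations respectively. Dilations map $\cZ$ to itself.

The following is the mean ergodic theorem, together with Wiener's lemma. It holds because $\Av_bU_bv$ is invariant and has the same inner products with invariant vectors as $v$.

\begin{fact}\label{fact:ergodic}
Let $H$ be $(\Q,+)$ or $\Q^\times$, and let $U$ be a unitary representation of $H$.
\begin{enumerate}
\item The vector $\Av_bU_bv$ is the orthogonal projection of $v$ on the invariant vectors.
\item If $\sigma$ is a finite complex measure on the dual group of $H$, then $\Av_b\hat\sigma(b)$ is the mass of the trivial character, and $\Av_b\abs{\hat\sigma(b)}^2=\sum_\omega\abs{\sigma(\set\omega)}^2$.
\item\label{point:matrix} As an element of $L^2$, each matrix coefficient $b\mapsto\ip{U_bv,v'}$ lies in the closed span of the characters of $H$.
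\end{enumerate}
\end{fact}

We also need a form of van der Corput's lemma.

\begin{lemma}\label{lemma:vdc}
Let $(v_b)$ be a bounded family in a Hilbert space. If $\Av_h\Av_b\abs{\ip{v_{b+h},v_b}}=0$, then $\Av_b\abs{\ip{v_b,y}}^2=0$ for every vector $y$.
\end{lemma}
\begin{proof}
Let $\alpha(h)$ be the inner average, and fix $\epsilon>0$ and $n$. Since $\set{h:\alpha(h)\ge\epsilon}$ is null, we may choose inductively $h_1,\ldots,h_n$ with $\alpha(h_j-h_i)<\epsilon$ for $i<j$. If $\abs g\le1$, then
\[
\norm[\Big]{\Av_bg(b)v_b}^2\le\Av_b\norm[\Big]{\frac1n\sum_ig(b+h_i)v_{b+h_i}}^2\le\epsilon+\frac{\sup_b\norm{v_b}^2}n.
\]
Hence $\Av_bg(b)v_b=0$. Now take for $g$ a multiple of $b\mapsto\overline{\ip{v_b,y}}$.
\end{proof}

Let $\hQ$ be the group of characters of $(\Q,+)$, written additively. It is a compact metrisable group, and a vector space over $\Q$ via $(r\xi)(t)\coloneqq\xi(rt)$. The letter $\chi$ always denotes a character of $\Q^\times$, extended by $\chi(0)\coloneqq1$.

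\begin{definition}\label{defin:phase}
For $\xi,\zeta\in\hQ$, let $e_\xi(x)\coloneqq\xi(x)$ and $q_\zeta(x)\coloneqq\zeta(x^2/2)$.
\begin{enumerate}
\item A \emph{phase} is a function $\nu=e_\xi q_\zeta$. It is \emph{trivial} iff $\xi=\zeta=0$.
\item We denote by $\cD$ the closed span in $L^2$ of the functions $\nu\chi$, and by $\cD_1$ that of the functions $e_\xi\chi$.
\item We call $f\in L^\infty$ a \emph{relative eigenfunction} iff there is a $\cZ$-measurable map $x\mapsto\theta_x$ from $\beta\Q$ to $\hQ$, its \emph{frequency}, such that $T_tf(x)=\theta_x(t)f(x)$ for all $t$ and almost all $x$.
\item Such an $f$ is \emph{diffuse} iff $\set{x:f(x)\ne0,\ \theta_x=\xi}$ is null for every $\xi$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:basics}
Relative eigenfunctions are closed under products and conjugation. They include $e_\xi$, with constant frequency $\xi$, and the elements of $L^\infty(\cZ)$, with frequency $0$. If $f$ has frequency $\theta$, then $M_rf$ has frequency $x\mapsto r\theta_{rx}$. Moreover,
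\begin{equation}\label{eq:square}
T_b(q_\zeta f)(x)=q_\zeta(b)\cdot(q_\zeta f)(x)\cdot\theta_x(b)\cdot e_\zeta(bx).
\end{equation}
This identity is what ties the sum $x+b$ to the product $bx$.
\end{remark}

\begin{lemma}\label{lemma:orth}
The following statements hold.
\begin{enumerate}
\item\label{point:orth1} Let $f$ be a relative eigenfunction with frequency $\theta$. If $\zeta\ne0$, or if $\theta\ne0$ almost everywhere on $\set{f\ne0}$, then $\int q_\zeta f\dd\mu=0$.
\item\label{point:orth2} If $\nu$ is a nontrivial phase and $\phi\in L^\infty(\cZ)$, then $\E(\nu\chi\phi\mid\cI)=0$ for every $\chi$.
\item\label{point:orth3} We have $\E(\nu\chi\mid\cI)=0$ unless both $\nu$ and $\chi$ are trivial. In particular, the functions $\nu\chi$ form an orthonormal basis of $\cD$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \Cref{fact:ergodic}, $\int f\dd\mu=\Av_t\int\theta_x(t)f(x)\dd\mu(x)=\int_{\theta=0}f\dd\mu$, which proves~\eqref{point:orth1} for $\zeta=0$. If $\zeta\ne0$ and $h\ne0$, then $T_h(q_\zeta f)\cdot\overline{q_\zeta f}$ is a relative eigenfunction with constant frequency $h\zeta\ne0$, so its integral vanishes. Thus the translates of $q_\zeta f$ are pairwise orthogonal. They all have the same integral, which must therefore be $0$.

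For~\eqref{point:orth2}, let $\nu=e_\xi q_\zeta$ and $F\coloneqq\nu\chi\phi$. For positive $r\ne1$, the function $M_rF\cdot\overline F$ is the product of $e_{(r-1)\xi}q_{(r^2-1)\zeta}$ and an element of $L^\infty(\cZ)$, so its integral vanishes by~\eqref{point:orth1}. Hence the $M_rF$, for $r>0$, are pairwise orthogonal, and their common projection on $L^2(\cI)$ is $0$. Finally,~\eqref{point:orth3} follows from~\eqref{point:orth2} and $M_r\chi=\chi(r)\chi$.
\end{proof}

\section{Orders that do not agree}\label{sec:orders}

In this section we encode the behaviour of $b+c$ and $bc$, when $c$ is chosen after $b$, by a function of two variables.

\begin{lemma}\label{lemma:kernel}
Let $(V_b)_{b\in\Q}$ be a family in $L^\infty$ with $\abs{V_b}\le1$. There is $W\in L^\infty(\mu\otimes\mu)$, with $\abs W\le1$, such that for every $y\in L^2$ the function $b\mapsto\int yV_b\dd\mu$ equals $\int W(\cdot,x)y(x)\dd\mu(x)$ in $L^2$. If all $V_b$ are nonnegative, then so is $W$.
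\end{lemma}
\begin{proof}
If $y_1,\ldots,y_n$ are orthonormal, then $\sum_i\abs{\int y_iV_b\dd\mu}^2\le1$ for every $b$. Hence the operator sending $y$ to $b\mapsto\int yV_b\dd\mu$ is Hilbert--Schmidt, and has a kernel $W$. The bounds on $W$ follow by integrating over rectangles.
\end{proof}

\begin{definition}
For $A\subseteq\Q$, we denote by $W_A$ the kernel of the family $V_b\coloneqq T_b1_A\cdot M_b1_A$. The \emph{overlap} of $A$ is $\iint W_A(x,y)W_A(y,x)\dd\mu(x)\dd\mu(y)$.
\end{definition}

The kernel can be as far from symmetric as possible.

\begin{example}\label{eg:odd}
Let $A$ be the set of nonzero rationals with odd $2$-adic valuation $v_2$. Each set $\set{c:v_2(c)\ge k}$ is a subgroup of infinite index, hence null. So for fixed $b$ and almost all $c$ we have $v_2(b+c)=v_2(c)$, and it follows that $W_A(x,y)=(1-1_A(x))1_A(y)$. This function has integral $1/4$, but the overlap of $A$ is $0$.
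\end{example}

\begin{proposition}\label{pr:criterion}
If $A$ has positive overlap, then there are unbounded sets $B,C\subseteq\Q$ with $B+C\subseteq A$ and $BC\subseteq A$.
\end{proposition}
\begin{proof}
Write $W$ for $W_A$, and let $G_b\coloneqq\set{c:b+c\in A,\ bc\in A}$, so that $c\in G_b$ iff $b\in G_c$. Call a pair $(U,V)$ of subsets of $\Q$ \emph{large} iff $W(x,y)W(y,x)$ has positive integral over $U\times V$. This notion is symmetric, and $(\Q,\Q)$ is large.

We claim that, if $(U,V)$ is large, then the set of $b\in U$ such that $(U,V\cap G_b)$ is large has positive measure. Let $\phi(y)\coloneqq1_V(y)\int_UW(x,y)W(y,x)\dd\mu(x)$. The pair $(U,V\cap G_b)$ is large iff $\int\phi1_{G_b}\dd\mu>0$. By the definition of $W$,
\[
\Av_b1_U(b)\int\phi1_{G_b}\dd\mu=\int\phi(y)\Bigl(\int_UW(x,y)\dd\mu(x)\Bigr)\dd\mu(y).
\]
The right hand side is positive, because $\phi$ has positive integral and the inner integral is positive wherever $\phi$ is. The claim follows.

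Start with $U_0=V_0=\Q$. Given a large pair $(U_n,V_n)$, use the claim to choose $b_n\in U_n$ with $\abs{b_n}>n$ such that $(U_n,V_{n+1})$ is large, where $V_{n+1}\coloneqq V_n\cap G_{b_n}$. Then choose $c_n\in V_{n+1}$ with $\abs{c_n}>n$ such that $(U_{n+1},V_{n+1})$ is large, where $U_{n+1}\coloneqq U_n\cap G_{c_n}$. We have $c_j\in G_{b_i}$ for $i\le j$ and $b_i\in G_{c_j}$ for $i>j$, as required.
\end{proof}

\section{What the sum contributes}\label{sec:sum}

For $f,y\in L^2$ and $g\in L^\infty$, we study the function
\[
k[f,g,y](b)\coloneqq\int y(x)f(x+b)g(bx)\dd\mu(x),
\]
which is bounded by $\norm f_2\norm g_\infty\norm y_2$. Let $\cQ$ be the $\sigma$-algebra generated by the functions $q_\zeta f_0$, where $f_0$ is a relative eigenfunction. These are closed under products and conjugation, so they span a dense subspace of $L^2(\cQ)$. We show in this section that $f$ matters only through $\E(f\mid\cQ)$.

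\begin{lemma}\label{lemma:bilinear}
Let $U$ be a unitary representation of $(\Q,+)$, let $P$ be the projection on its invariant vectors, and let $(u_h)$, $(w_s)$ be bounded families. Then
\[
\Av_h\Av_s\ip{U_{h^2s}u_h,w_s}=\Av_h\Av_s\ip{u_h,Pw_s}.
\]
\end{lemma}
\begin{proof}
By linearity, we may assume $Pw_s=0$ and $\norm{w_s}\le1$. Let $y_h\coloneqq\Av_sU_{-h^2s}w_s$, so that $Py_h=0$ and the left hand side is $\Av_h\ip{u_h,y_h}$. If $F$ is a finite set of rationals with distinct squares, then
\[
\sum_{h\in F}\norm{y_h}^2=\Av_s\ip[\Big]{\sum_{h\in F}U_{h^2s}y_h,w_s}\le\Bigl(\Av_s\norm[\Big]{\sum_{h\in F}U_{h^2s}y_h}^2\Bigr)^{1/2}=\Bigl(\sum_{h\in F}\norm{y_h}^2\Bigr)^{1/2},
\]
since the cross terms vanish by \Cref{fact:ergodic}. Therefore $\sum_h\norm{y_h}^2\le2$, and $\Av_h\norm{y_h}=0$.
\end{proof}

The next lemma is well known for actions of $\Z$, see~\cite{FH}. We include the proof.

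\begin{lemma}\label{lemma:wm}
If $f\in L^\infty$ is orthogonal to all relative eigenfunctions, then
\[
\Av_h\norm{\E(T_hf\cdot\overline f\mid\cZ)}_2^2=0.
\]
\end{lemma}
\begin{proof}
For almost every $x$, the function $h\mapsto\E(T_hf\cdot\overline f\mid\cZ)(x)$ is positive definite. It is thus the Fourier transform of a measure $\sigma_x$ on $\hQ$, which depends $\cZ$-measurably on $x$. Apply \Cref{fact:ergodic} to the measure with Fourier transform $\int\abs{\hat\sigma_x}^2\dd\mu(x)$. We find that the average in the statement is $\int\sum_\xi\sigma_x(\set\xi)^2\dd\mu(x)$.

Suppose this is positive. Let $\theta_x$ be an atom of $\sigma_x$ of maximal mass, the least one in a fixed Borel linear order on $\hQ$, and let $\theta_x\coloneqq0$ if there are no atoms. Since $\theta$ is $\cZ$-measurable, the operators $U_tF(x)\coloneqq\overline{\theta_x(t)}F(x+t)$ form a unitary representation. The function $f_0\coloneqq\Av_tU_tf$ is bounded and $U$-invariant, so it is a relative eigenfunction. But $\ip{f_0,f}=\int\sigma_x(\set{\theta_x})\dd\mu(x)>0$, again by \Cref{fact:ergodic}, a contradiction.
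\end{proof}

\begin{proposition}\label{pr:sum}
Let $f,g\in L^\infty$ and $y\in L^2$. If $\E(f\mid\cQ)=0$, then $k[f,g,y]=0$ in $L^2$.
\end{proposition}
\begin{proof}
We apply \Cref{lemma:vdc} to $v_b\coloneqq T_bf\cdot M_bg$. Set
\[
D_h\coloneqq T_hf\cdot\overline f,\qquad u_h\coloneqq M_{1/h}D_h,\qquad w_s\coloneqq M_sg\cdot M_{s+1}\overline g.
\]
For $b=hs$, replacing $x$ by $x/h$ in the integral gives
\[
\ip{v_{b+h},v_b}=\int D_h(x+hs)\,g(h(s+1)x)\,\overline{g(hsx)}\dd\mu(x)=\ip{T_{h^2s}u_h,w_s}.
\]
It is therefore enough to prove that $\Av_h\Av_s\abs{\ip{T_{h^2s}u_h,w_s}}^2=0$.

Let $H_\xi\subseteq L^2$ be the eigenspace of $T$ with constant eigenvalue $\xi$, and let $P_\xi$ be the projection on it. The invariant vectors of the representation $T\otimes\overline T$ form the space $\bigoplus_\xi H_\xi\otimes\overline{H_\xi}$. By \Cref{lemma:bilinear}, our average equals $\Av_h\ip{u_h\otimes\overline{u_h},z}$ for a fixed vector $z$ in this space. We may approximate $z$ by finite sums of its components $z_\xi$, and $\abs{\ip{u_h\otimes\overline{u_h},z_\xi}}\le\norm{P_\xi u_h}^2\norm{z_\xi}$. So we are left to show that $\Av_h\norm{P_\xi u_h}^2=0$ for each $\xi$.

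Let $f'\coloneqq q_{-\xi}f$. Then $T_hf'\cdot\overline{f'}=q_{-\xi}(h)e_{-h\xi}D_h$, whence
\[
\norm{P_\xi u_h}=\norm{P_{h\xi}D_h}=\norm{\E(e_{-h\xi}D_h\mid\cZ)}_2=\norm{\E(T_hf'\cdot\overline{f'}\mid\cZ)}_2.
\]
By assumption $f'$ is orthogonal to all relative eigenfunctions, and \Cref{lemma:wm} applies.
\end{proof}

\section{The first coordinate only sees characters}\label{sec:first}

By~\eqref{eq:square}, it remains to understand the interaction between a variable additive character $\theta_x(b)$ and a function of $bx$. The idea is that, if they correlate, then the dilates of $\theta$ must often differ from $\theta$ by a constant. A commutator argument in the style of Jordan and Zassenhaus then shows that all these constants come from a single element of $\hQ$.

For a map $\theta\colon\beta\Q\to\hQ$ and $r\in\Q^\times$, we write $\theta^r_x\coloneqq r\theta_{x/r}$. A change of variable gives
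\begin{equation}\label{eq:dilate}
\int y(x)\,\theta_x(rb)\,w(rbx)\dd\mu(x)=\int y(x/r)\,\theta^r_x(b)\,w(bx)\dd\mu(x).
\end{equation}

\begin{proposition}\label{pr:twisted}
Let $\theta\colon\beta\Q\to\hQ$ be measurable, $w\in L^\infty$ and $y\in L^2$. Then the function $b\mapsto\int y(x)\theta_x(b)w(bx)\dd\mu(x)$ belongs to $\cD_1$.
\end{proposition}
\begin{proof}
We may assume $\abs w\le1$. Let $W$ be the kernel of the family $V_b(x)\coloneqq\theta_x(b)w(bx)$. The map $x\mapsto W(\cdot,x)$ is measurable, with values in a separable subspace of $L^2$, and the function in the statement is $\int y(x)W(\cdot,x)\dd\mu(x)$. If the conclusion fails, then the essential range of this map contains some $k\notin\cD_1$. Note that $\abs k\le1$ and $k\ne0$.

Fix $\epsilon>0$ smaller than $\norm k_2^3/24$ and than the distance of $k$ from $\cD_1$. The set $Y$ of those $x$ with $\norm{W(\cdot,x)-k}_2<\epsilon$ has positive measure. For every $S\subseteq Y$ of positive measure we have
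\begin{equation}\label{eq:close}
\norm{k_S-k}_2\le\epsilon,\qquad\text{where }k_S(b)\coloneqq\frac1{\mu(S)}\int_S\theta_x(b)w(bx)\dd\mu(x).
\end{equation}
We will find such an $S$ with $k_S\in\cD_1$, which contradicts the choice of $\epsilon$. Define
\[
S_{r,\xi}\coloneqq\set{x\in Y\cap rY:\theta_x=\theta^r_x+\xi},\qquad a(r)\coloneqq\sum_{\xi\in\hQ}\mu(S_{r,\xi})^2,
\]
and let $\delta\coloneqq\mu(Y)^2\norm{k_Y}_2^2$, which is positive by~\eqref{eq:close}.

\smallskip
\emph{Step 1: for all $r_1,\ldots,r_n\in\Q^\times$, not necessarily distinct, we have}
\begin{equation}\label{eq:many}
\sum_{i,j}a(r_i/r_j)\ge\delta^2n^2.
\end{equation}
Let $F_{i,b}(x)\coloneqq1_{r_iY}(x)\theta^{r_i}_x(b)$. By~\eqref{eq:dilate} we have $\int F_{i,b}(x)w(bx)\dd\mu(x)=\mu(Y)k_Y(r_ib)$. Hence, by the Cauchy--Schwarz inequality,
\begin{align*}
n\delta&=\Av_b\iint\Bigl(\sum_iF_{i,b}(x)\overline{F_{i,b}(x')}\Bigr)w(bx)\overline{w(bx')}\dd\mu(x)\dd\mu(x')\\
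&\le\Bigl(\sum_{i,j}\Av_b\abs{\ip{F_{i,b},F_{j,b}}}^2\Bigr)^{1/2}.
\end{align*}
By \Cref{fact:ergodic}, the term of index $(i,j)$ is the sum of the squared masses of the atoms in the distribution of $\theta^{r_j}-\theta^{r_i}$ on $r_iY\cap r_jY$. Replacing $x$ by $r_jx$ shows that this sum is $a(r_i/r_j)$.

\smallskip
\emph{Step 2: there is $\xi_0\in\hQ$ such that $\mu(S_{r,\xi})>0$ implies $\xi=(1-r)\xi_0$.}
Let $R$ be the set of pairs $(r,\xi)$ with $\mu(S_{r,\xi})>0$. For such a pair, and $S\coloneqq S_{r,\xi}$, equation~\eqref{eq:dilate} gives $k_S=e_\xi M_rk_{S/r}$. Both $S$ and $S/r$ are contained in $Y$, so by~\eqref{eq:close} the unitary operator $e_\xi M_r$ moves $k$ by at most $2\epsilon$. If $(r',\xi')$ is a second pair in $R$, then
\[
(e_\xi M_r)(e_{\xi'}M_{r'})=e_\tau\,(e_{\xi'}M_{r'})(e_\xi M_r),\qquad\text{where }\tau\coloneqq(1-r')\xi-(1-r)\xi'.
\]
Each of the two products moves $k$ by at most $4\epsilon$, so $\norm{e_\tau k-k}_2\le8\epsilon<\norm k_2^3/3$.

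Suppose $\tau\ne0$. Since $\hQ$ is torsion-free, all nonzero powers of $e_\tau$ have integral $0$, so $e_\tau$ is uniformly distributed on the circle. For $\eta\coloneqq\norm k_2^2/2$, the set where $\abs{e_\tau-1}<\eta$ then has measure at most $\eta$. As $\abs k\le1$, we obtain
\[
\norm{e_\tau k-k}_2^2\ge\eta^2\bigl(\norm k_2^2-\eta\bigr)=\norm k_2^6/8,
\]
a contradiction. So $\tau=0$ for any two pairs in $R$. Applying~\eqref{eq:many} to $n>\delta^{-2}$ distinct elements, we see that $R$ contains a pair $(r',\xi')$ with $r'\ne1$. We set $\xi_0\coloneqq\xi'/(1-r')$.

\smallskip
\emph{Step 3: conclusion.}
Let $\Q^\times$ act on $\beta\Q\times\hQ$ by $r\cdot(x,\xi)\coloneqq(rx,r\xi)$. Let $Y^*$ be the graph of $\theta-\xi_0$ over $Y$, and let $\Omega\coloneqq\bigcup_rr\cdot Y^*$. This is a countable union of graphs. We equip it with the $\sigma$-finite invariant measure $\lambda$ obtained by integrating the counting measure on the fibres against $\mu$. By Step~2,
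\[
\lambda(Y^*\cap r\cdot Y^*)=\mu(S_{r,(1-r)\xi_0})\ge a(r).
\]
So~\eqref{eq:many} says that every convex combination of the functions $1_{r\cdot Y^*}$ has norm at least $\delta$ in $L^2(\lambda)$. Therefore the invariant function $p\coloneqq\Av_r1_{r\cdot Y^*}$ is nonzero, and $\int_{Y^*}p\dd\lambda=\norm p^2>0$. For small $\rho>0$, the set $\Omega'\coloneqq\set{p>\rho}$ is invariant, has finite measure, and meets $Y^*$ in a set of positive measure.

Let $S\subseteq Y$ be the projection of $Y^*\cap\Omega'$, and let $\Phi(x,\xi)\coloneqq\xi(1)w(x)$. Then
\[
k_S(b)=\frac{\xi_0(b)}{\mu(S)}\int_{Y^*\cap\Omega'}\Phi(b\cdot\omega)\dd\lambda(\omega).
\]
Since $\Phi$ is bounded, the integral is a matrix coefficient of the representation of $\Q^\times$ on $L^2(\Omega')$. By point~\eqref{point:matrix} of \Cref{fact:ergodic} we have $k_S\in\cD_1$, as desired.
\end{proof}

\begin{theorem}\label{thm:first}
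For all $f,g\in L^\infty$ and $y\in L^2$ we have $k[f,g,y]\in\cD$. In particular, $W_A\in\cD\otimes L^2$ for every $A\subseteq\Q$.
\end{theorem}
\begin{proof}
By \Cref{pr:sum} we may replace $f$ by $\E(f\mid\cQ)$. By linearity and continuity, we may then assume that $f=q_\zeta f_0$, where $f_0$ is a relative eigenfunction with frequency $\theta$. By~\eqref{eq:square},
\begin{equation}\label{eq:reduced}
k[f,g,y](b)=q_\zeta(b)\int(yf)(x)\,\theta_x(b)\,(e_\zeta g)(bx)\dd\mu(x).
\end{equation}
This lies in $q_\zeta\cD_1\subseteq\cD$ by \Cref{pr:twisted}.
\end{proof}

\section{Some Fourier analysis}\label{sec:fourier}

\Cref{thm:first} says nothing about the second variable of $W_A$. This will not matter, because in the overlap each variable occurs once in the first position. So we only need the coefficients of $W_A$ against pairs of basis elements of $\cD$.

Throughout this section we fix $g\in L^\infty$, phases $\nu_1=e_{\xi_1}q_{\zeta_1}$ and $\nu_2$, and characters $\chi_1,\chi_2$. We consider the continuous linear functional on $L^2$ given by
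\[
\Lambda(f)\coloneqq\Av_b\nu_1(b)\chi_1(b)\,k[f,g,\nu_2\chi_2](b).
\]

\begin{lemma}\label{lemma:diffuse}
If $f=q_\zeta f_0$, with $f_0$ a diffuse relative eigenfunction, then $\Lambda(f)=0$.
\end{lemma}
\begin{proof}
By~\eqref{eq:reduced} and \Cref{pr:twisted} we have $k[f,g,\nu_2\chi_2]\in q_\zeta\cD_1$, so $\Lambda(f)=0$ unless $\zeta=-\zeta_1$. In that case, let $\theta$ be the frequency of $f_0$ plus the constant $\xi_1$, and set $F\coloneqq\nu_2\chi_2f$ and $w\coloneqq e_\zeta g$. By~\eqref{eq:reduced} and~\eqref{eq:dilate}, for every $r\in\Q^\times$ we have
\[
\Lambda(f)=\Av_b\chi_1(b)\int\chi_1(r)F(x/r)\,\theta^r_x(b)\,w(bx)\dd\mu(x).
\]
Sum over $r=1,\ldots,n$, and apply the Cauchy--Schwarz inequality and \Cref{fact:ergodic}. After a change of variable, this gives
\[
n^2\abs{\Lambda(f)}^2\le\norm w_\infty^2\sum_{r,r'\le n}\abs{I(r/r')},\qquad\text{where }I(\rho)\coloneqq\int_{\set{x:\theta_{\rho x}=\rho\theta_x}}F\cdot M_\rho\overline F\dd\mu.
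\]
It suffices to show that $I(\rho)=0$ for positive $\rho\ne1$, since then $\abs{\Lambda(f)}^2=O(1/n)$.

Write $F=\chi_2q_{\zeta'}F_0$, where $F_0$ is a diffuse relative eigenfunction whose frequency is $\theta+\xi'$ for some constant $\xi'$. The domain of integration belongs to $\cZ$. On it, the integrand is a constant multiple of $q_{(1-\rho^2)\zeta'}F_0\cdot M_\rho\overline{F_0}$, and $F_0\cdot M_\rho\overline{F_0}$ has frequency
\[
\theta_x+\xi'-\rho(\theta_{\rho x}+\xi')=(1-\rho^2)\theta_x+(1-\rho)\xi'.
\]
This is nonzero almost everywhere on $\set{F_0\ne0}$, because $F_0$ is diffuse. Point~\eqref{point:orth1} of \Cref{lemma:orth} gives $I(\rho)=0$.
\end{proof}

For $f\in L^\infty$, we denote by $f^\flat$ the conditional expectation of $f$ on the $\sigma$-algebra generated by $\cZ$ and the phases. This is the projection of $f$ on the closed span $\mathcal S$ of the functions $\nu\phi$, with $\phi\in L^\infty(\cZ)$.

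\begin{proposition}\label{pr:coefficients}
Let $f\in L^\infty$. If $\nu_1\ne\nu_2$, then $\Lambda(f)=0$. If $\nu_1=\nu_2$, then
\[
\Lambda(f)=\int\E(\nu_1\chi_2\overline{\chi_1}f^\flat\mid\cI)\,\E(e_{-\zeta_1}\chi_1g\mid\cI)\dd\mu.
\]
\end{proposition}
\begin{proof}
Splitting according to the atoms of its frequency, we may write each relative eigenfunction as a diffuse one plus countably many of the form $e_\xi\phi$. If $f_0$ is diffuse, then $q_\zeta f_0$ is orthogonal to $\mathcal S$ by \Cref{lemma:orth}. So $L^2(\cQ)$ is the orthogonal sum of $\mathcal S$ and the closed span of these functions. By \Cref{pr:sum} and \Cref{lemma:diffuse}, it follows that $\Lambda(f)=\Lambda(f^\flat)$.

We may thus assume that $f=\nu\phi$, with $\nu=e_\xi q_\zeta$ and $\phi\in L^\infty(\cZ)$. By~\eqref{eq:square},
\[
\Lambda(f)=\Av_b(\nu_1\nu\chi_1)(b)\int\nu_2\chi_2f\cdot M_b(e_\zeta g)\dd\mu.
\]
The integral is a matrix coefficient of $M$. By \Cref{fact:ergodic} and \Cref{lemma:orth}, we have $\Lambda(f)=0$ unless $\nu_1\nu$ is trivial. When $\nu_1\nu$ is not trivial, the integral in the statement vanishes too, by point~\eqref{point:orth2} of \Cref{lemma:orth}.

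Suppose then that $\nu_1\nu$ is trivial, so $\zeta=-\zeta_1$. Since $\chi_1(b)M_b(e_\zeta g)=\overline{\chi_1}M_b(e_\zeta\chi_1g)$, \Cref{fact:ergodic} gives
\[
\Lambda(f)=\int\E(\nu_2\chi_2\overline{\chi_1}f\mid\cI)\,\E(e_{-\zeta_1}\chi_1g\mid\cI)\dd\mu.
\]
For $\nu_2=\nu_1$ this is the required formula. For $\nu_2\ne\nu_1$ the phase $\nu_2\nu$ is nontrivial, and the first factor vanishes.
\end{proof}

\section{Schur triples in a compact group}\label{sec:schur}

Fix a partition $\Q=A_1\cup\ldots\cup A_m$, and let $f_j\coloneqq1_{A_j}$. By \Cref{lemma:orth}, the spaces $\nu\chi L^2(\cI)$ are pairwise orthogonal. We may therefore choose countable groups $\Psi\le\hQ$ and $\Xi\le\widehat{\Q^\times}$ such that, for all $j$, both $\E(e_\xi q_\zeta\chi f_j\mid\cI)$ and $\E(e_\xi q_\zeta\chi f_j^\flat\mid\cI)$ vanish unless $\xi,\zeta\in\Psi$ and $\chi\in\Xi$.

Let $L$ and $\Gamma$ be the compact duals of the discrete groups $\Psi$ and $\Xi$, and let $N\coloneqq L\times L$. We write $N$ additively and $\Gamma$ multiplicatively, and integrate over them against Haar measure.

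\begin{definition}
Let $\pi=(\pi_N,\pi_\Gamma)\colon\beta\Q\to N\times\Gamma$ be given by
\[
\pi_N(x)\coloneqq\bigl(\xi\mapsto e_\xi(x),\ \zeta\mapsto q_\zeta(x)\bigr),\qquad\pi_\Gamma(x)\coloneqq\bigl(\chi\mapsto\chi(x)\bigr).
\]
\end{definition}

This map plays the role that the projection $\beta\Z\to\hat\Z$ has in~\cite{SD}. It identifies the characters of $N\times\Gamma$ with the functions $e_\xi q_\zeta\chi$, for $\xi,\zeta\in\Psi$ and $\chi\in\Xi$. By point~\eqref{point:orth3} of \Cref{lemma:orth}, $\pi$ is uniformly distributed and independent of $\cI$. Hence the conditional expectations of $f_j$ and $f_j^\flat$ on the $\sigma$-algebra generated by $\pi$ and $\cI$ have the form $h_j(\pi(x),x)$ and $h_j^\flat(\pi(x),x)$, for measurable functions
\[
h_j,h_j^\flat\colon N\times\Gamma\times(\beta\Q,\cI)\to[0,1].
\]

\begin{remark}\label{rem:support}
We may assume that $\sum_jh_j=1$ everywhere, and that $h_j^\flat>0$ wherever $h_j>0$. Indeed, $f_j^\flat$ vanishes almost everywhere on the set where $h_j^\flat(\pi(x),x)=0$. As $f_j^\flat$ is a conditional expectation of $f_j\ge0$, so does $f_j$, and hence so does $h_j(\pi(x),x)$.
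\end{remark}

For $n\in N$ and $\beta,\gamma\in\Gamma$, we define
\[
K_j(n,\beta,\gamma)\coloneqq\int_{\beta\Q}\int_L\int_Lh_j^\flat\bigl(n+(0,\eta),\gamma,z\bigr)\,h_j\bigl((\eta,\eta'),\beta\gamma,z\bigr)\dd\eta\dd\eta'\dd\mu(z).
\]
The two factors correspond to $b+c$ and to $bc$. The variable $\eta$ stands for the linear phases of $bc$, which also enter the quadratic phases of $b+c$.

\begin{lemma}\label{lemma:model}
The overlap of $A_j$ equals $\int K_j(n,\beta,\gamma)K_j(n,\gamma,\beta)\dd n\dd\beta\dd\gamma$.
\end{lemma}
\begin{proof}
By \Cref{thm:first}, the kernel $W_{A_j}$ lies in $\cD\otimes L^2$, and its transpose lies in $L^2\otimes\cD$. So their inner product does not change if we project both on $\cD\otimes\cD$. It suffices to show that the projection of $W_{A_j}$ is
\[
(x,y)\mapsto K_j\bigl(\pi_N(x)+\pi_N(y),\pi_\Gamma(x),\pi_\Gamma(y)\bigr).
\]
This function belongs to $\cD\otimes\cD$, so we compare integrals against $(\nu_1\chi_1)(x)(\nu_2\chi_2)(y)$. For $W_{A_j}$ these are given by \Cref{pr:coefficients}, with $f=g=f_j$. Both integrals vanish unless $\nu_1=\nu_2=e_\xi q_\zeta$ with $\xi,\zeta\in\Psi$, and $\chi_1,\chi_2\in\Xi$.

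In the remaining case, the integral for the displayed function is
\[
\int\nu_1(n)\chi_1(\beta)\chi_2(\gamma)K_j(n,\beta,\gamma)\dd n\dd\beta\dd\gamma.
\]
Substituting $n'\coloneqq n+(0,\eta)$ and $\beta'\coloneqq\beta\gamma$ turns it into the integral over $z$ of the product of
\[
\int\nu_1(n')(\chi_2\overline{\chi_1})(\gamma)h_j^\flat(n',\gamma,z)\dd n'\dd\gamma
\quad\text{and}\quad
\int\overline{\eta(\zeta)}\chi_1(\beta')h_j\bigl((\eta,\eta'),\beta',z\bigr)\dd\eta\dd\eta'\dd\beta'.
\]
These are $\E(\nu_1\chi_2\overline{\chi_1}f_j^\flat\mid\cI)(z)$ and $\E(e_{-\zeta}\chi_1f_j\mid\cI)(z)$, in agreement with \Cref{pr:coefficients}.
\end{proof}

The only asymmetry left is that the sum inherits the coordinate $\gamma$ of the later element. Schur's theorem removes it.

\begin{proposition}\label{pr:overlap}
For some $j\le m$, the set $A_j$ has positive overlap.
\end{proposition}
\begin{proof}
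For $t\in N$, let
\[
\Theta_j(t)\coloneqq\int h_j(n,\beta,z)\,h_j(n,\gamma,z)\,h_j(n+t,\beta\gamma,z)\dd n\dd\beta\dd\gamma\dd\mu(z).
\]
We first show that $\sum_j\Theta_j(0)>0$. Fix $n$ and $z$, and colour $\gamma\in\Gamma$ by the least $j$ with $h_j(n,\gamma,z)\ge1/m$. By Ramsey's theorem, there is $R$ such that every $m$-colouring of the pairs from $\set{1,\ldots,R}$ has a monochromatic triangle. Choose $\gamma_1,\ldots,\gamma_R\in\Gamma$ independently and uniformly, and give the pair $k<l$ the colour of $\gamma_l/\gamma_k$. For $k<l<l'$, the elements $\gamma_l/\gamma_k$ and $\gamma_{l'}/\gamma_l$ are independent and uniform. So the pairs $(\beta,\gamma)$ with $\set{\beta,\gamma,\beta\gamma}$ monochromatic have measure at least $R^{-3}$, and $\sum_j\Theta_j(0)\ge(mR)^{-3}$.

Fix $j$ with $\Theta_j(0)>0$. Translations act continuously on $L^1$, so $\Theta_j$ is continuous, and $\int_N\Theta_j(t)\dd t>0$. Consider
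\[
K'(n,\beta,\gamma)\coloneqq\int h_j\bigl(n+(0,\eta),\beta,z\bigr)\,h_j\bigl(n+(0,\eta),\gamma,z\bigr)\,h_j\bigl((\eta,\eta'),\beta\gamma,z\bigr)\dd\eta\dd\eta'\dd\mu(z).
\]
When $n,\eta,\eta'$ are independent and uniform, so are $n+(0,\eta)$ and $(\eta,\eta')$. Hence the integral of $K'$ is $\int_N\Theta_j(t)\dd t>0$. By \Cref{rem:support}, wherever $K'(n,\beta,\gamma)$ is positive, so are both $K_j(n,\beta,\gamma)$ and $K_j(n,\gamma,\beta)$. We conclude by \Cref{lemma:model}.
\end{proof}

\begin{theorem}\label{thm:main}
For every finite colouring of the positive rationals there are a colour class $A$ and infinite sets $B,C$ of positive rationals with $(B+C)\cup BC\subseteq A$. For all nonprincipal ultrafilters $u\ni B$ and $v\ni C$, the set $A$ belongs to $u\oplus v$, $v\oplus u$, $u\odot v$ and $v\odot u$.
\end{theorem}
\begin{proof}
Extend the colouring to $\Q$ by giving a new colour to all $x\le0$. By \Cref{pr:overlap} and \Cref{pr:criterion}, there are a colour class $A$ and unbounded sets $B,C\subseteq\Q$ with $(B+C)\cup BC\subseteq A$.

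Suppose that $A$ is the new class. Then $B$ and $C$ are bounded above, so both contain negative elements, and some product is positive, a contradiction. Hence all $b+c$ and all $bc$ are positive, and so are all $b$ and $c$. The last statement is immediate from the definitions of $\oplus$ and $\odot$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:final}

The proof relies on a measure that is invariant under both translations and dilations. No such measure exists on $\beta\N$, since $2\N$ would have measure both $1$ and $1/2$. For this reason our argument does not reach the natural numbers.

\begin{problem}
Does every finite colouring of $\N$ admit infinite sets $B,C$ such that $(B+C)\cup BC$ is monochromatic?
\end{problem}

Over $\Q$, one may ask for the summands to have the same colour as well. This would be an infinite version of the theorem of Bowen and Sabok. \Cref{pr:criterion} and \Cref{thm:first} adapt to that setting. \Cref{lemma:diffuse} does not, because it uses that the weight on the later variable lies in $\cD$.

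\begin{problem}
Does every finite colouring of $\Q$ admit infinite sets $B,C$ such that $B\cup C\cup(B+C)\cup BC$ is monochromatic?
\end{problem}

Finally, we do not know whether one may take $u=v$ in the Main Theorem, that is, whether every finite colouring of $\Q$ admits an infinite set with all pairwise sums and products of one colour. Over $\N$ this fails by~\cite{hindman}. In our setting it would require information about $W_A$ along the diagonal, which the overlap does not see.

\begin{thebibliography}{99}

\bibitem{alweiss}
R.~Alweiss, \emph{Monochromatic sums and products over $\mathbb Q$}, arXiv:2307.08901.

\bibitem{bergelson}
V.~Bergelson, \emph{Sets of recurrence of $\mathbb Z^m$-actions and properties of sets of differences in $\mathbb Z^m$}, J. London Math. Soc. (2) \textbf{31} (1985), 295--304.

\bibitem{BHL}
V.~Bergelson, N.~Hindman and I.~Leader, \emph{Additive and multiplicative Ramsey theory in the reals and the rationals}, J. Combin. Theory Ser. A \textbf{85} (1999), 41--68.

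\bibitem{BM}
V.~Bergelson and J.~Moreira, \emph{Ergodic theorem involving additive and multiplicative actions of a field and $\{x+y,xy\}$ patterns}, Ergodic Theory Dynam. Systems \textbf{37} (2017), 673--692.

\bibitem{BS}
M.~Bowen and M.~Sabok, \emph{Monochromatic products and sums in the rationals}, Forum Math. Pi \textbf{12} (2024).

\bibitem{DJ}
M.~Di Nasso and R.~Jin, \emph{From Schur's theorem to the pairwise sum theorem}, Integers \textbf{25} (2025), A105.

\bibitem{RW}
M.~Di Nasso, L.~Luperi Baglini, M.~Mamino, R.~Mennuni and M.~Ragosta, \emph{Ramsey's witnesses}, arXiv:2503.09246.

\bibitem{SD}
M.~Di Nasso, L.~Luperi Baglini, R.~Mennuni, M.~Pierobon and M.~Ragosta, \emph{Self-divisible ultrafilters and congruences in $\beta\mathbb Z$}, arXiv preprint, February 2023.

\bibitem{FH}
N.~Frantzikinakis and B.~Host, \emph{Weighted multiple ergodic averages and correlation sequences}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 81--142.

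\bibitem{GS}
B.~Green and T.~Sanders, \emph{Monochromatic sums and products}, Discrete Anal. (2016), arXiv:1510.08733.

\bibitem{hindman}
N.~Hindman, \emph{Partitions and pairwise sums and products}, J. Combin. Theory Ser. A \textbf{37} (1984), 46--60.

\bibitem{HIL}
N.~Hindman, M.-R.~Ivan and I.~Leader, \emph{Some new results on monochromatic sums and products in the rationals}, New York J. Math. \textbf{29} (2023), 301--322.

\bibitem{host}
B.~Host, \emph{A short proof of a conjecture of Erd\H os proved by Moreira, Richter and Robertson}, Discrete Anal. (2019).

\bibitem{kousek}
I.~Kousek, \emph{Revisiting sums and products in countable and finite fields}, arXiv:2407.03304.

\bibitem{KMRR}
B.~Kra, J.~Moreira, F.~K.~Richter and D.~Robertson, \emph{Problems on infinite sumset configurations in the integers and beyond}, arXiv:2311.06197.

\bibitem{moreira}
J.~Moreira, \emph{Monochromatic sums and products in $\mathbb N$}, Ann. of Math. (2) \textbf{185} (2017), 1069--1090.

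\bibitem{MRR}
J.~Moreira, F.~K.~Richter and D.~Robertson, \emph{A proof of a sumset conjecture of Erd\H os}, Ann. of Math. (2) \textbf{189} (2019), 605--652.

\bibitem{openai}
OpenAI, \emph{Monochromatic finite sums and products in the positive integers}, preprint, September 2026, \url{github.com/openai/math}.

\end{thebibliography}
\end{document}
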